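\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Chow}{Chow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rk}{rk}
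\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hilb}{Hilb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[Rationality of $K$-theoretic descendent series]{Rationality of the $K$-theoretic descendent series of stable pairs on threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the generating series of equivariant $K$-theoretic stable pair invariants, with arbitrary descendents, of a smooth quasi-projective threefold $X$. We show that its pushforward to the Chow variety of the total space of $K_X$ is always a rational function of the box-counting variable. It follows that the series itself is rational for all toric threefolds, Fano threefolds, local curves and local surfaces, and for all Calabi--Yau threefolds with a torus scaling the volume form. For these threefolds this establishes the rationality predicted by Nekrasov and Okounkov. As an application, the three-leg descendent vertex is a rational linear combination of products of one-leg vertices, and the capped three-leg descendent vertex is rational.
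\end{abstract}

\maketitle
\tableofcontents

\section{\textbf{Introduction}}

The $K$-theoretic Donaldson--Thomas theory of a threefold is expected to compute an index of membranes in a Calabi--Yau fivefold \cite{NO}. In this picture the box-counting variable $z$ becomes an equivariant parameter, so the generating series should be rational in $z$. This expectation is a main motivation for studying capped vertex functions, since quasimaps to $\Hilb(\bC^2)$ are stable pairs on a local curve \cite{Ok}.

Smirnov \cite{Sm} proved that the capped descendent vertex with one leg is rational, and Zhu \cite{Zh} extended this to all Nakajima quiver varieties. Their proofs use quantum loop groups and their difference equations. A toric threefold requires the vertex with three legs, and a general threefold has no such description. For two legs and no descendents there is an explicit formula of Kononov, Okounkov and Osinenko \cite{KOO}.

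In cohomology the corresponding statement is a conjecture of Pandharipande and Thomas \cite{PT1,PT2}. It was proved for Calabi--Yau threefolds by Bridgeland and Toda \cite{Br,To}, and for toric threefolds by Pandharipande and Pixton \cite{PP}. Pardon \cite{Pa} treated primary insertions for nef $-K_X$. Anderson and Joyce \cite{AJ} recently proved it for curve classes all of whose effective summands have positive anticanonical degree, and so did Karpov and Moreira \cite{KM2} under a condition on Hodge numbers. These results do not give rationality in equivariant $K$-theory. Riemann--Roch only controls each order of the expansion in the equivariant parameters, and the order of the poles in $z$ grows with the order of the expansion.

Here we prove a rationality theorem in equivariant $K$-theory which has no positivity assumption and which covers these families of threefolds by one argument.

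\subsection{The descendent series of stable pairs}
Let $X$ be a smooth connected quasi-projective complex threefold with an action of a torus $T$, possibly trivial. Let $\bK$ be the fraction field of the representation ring $R(T)$. We write $K_T$ and $G_T$ for the Grothendieck groups of equivariant vector bundles and coherent sheaves, and a subscript $\loc$ for $\otimes_{R(T)}\bK$.

For $\beta\in H_2(X,\bZ)$, let $P_n(X,\beta)$ be the moduli space of stable pairs $s:\cO_X\to F$ with proper support, $[F]=\beta$ and Euler characteristic $n$. Taking the cycle of $F$ gives a proper map $\pi$ to the Chow variety $\Chow_\beta(X)$. Write $\chi$ for the derived pushforward along $X$, and put
\begin{equation}\label{series}
\begin{aligned}
\widehat{\cO}_{\vir}&=\cO_{\vir}\otimes\det\chi(F)^{-1},\\
Z_\beta^{\tau}(z)&=\sum_n(-z)^n\,\pi_*(\widehat{\cO}_{\vir}\otimes\tau)\ \in\ G_T(\Chow_\beta(X))_{\loc}((z)).
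\end{aligned}
\end{equation}
The descendent $\tau$ may be any polynomial in Schur functors of the classes $\chi(\gamma\otimes F)$, $\gamma\in K_T(X)$, and of their duals. Definition \ref{descendent} allows somewhat more. When $\Chow_\beta(X)^T$ is proper, the Euler characteristic of \eqref{series} is the usual numerical series in $\bK((z))$.

Let $Y$ be the total space of $K_X$, and let $i:\Chow_\beta(X)\to\Chow_\beta(Y)$ be induced by the zero section. Degrees are taken with respect to a polarisation fixed in Section \ref{defs}.

\begin{thm}[See Theorem \ref{main}]\label{introA}
For all $X$, $T$, $\beta$ and $\tau$, the series $i_*Z_\beta^\tau(z)$ is rational. It becomes a Laurent polynomial after multiplication by finitely many factors
\[
1-wz^e,\qquad w\text{ a character of }T,\quad 1\le e\le\deg\beta .
\]
\end{thm}

We call $\beta$ \textbf{confined} if every $T$-invariant effective cycle of class $\beta$ in $Y$ lies in the zero section. For such classes $i_*$ is an isomorphism.

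\begin{thm}[See Theorem \ref{confined} and Proposition \ref{NOtwist}]\label{introB}
If $\beta$ is confined, then $Z^\tau_\beta(z)$ is rational, with denominators as above. So is the series defined with the symmetrised virtual structure sheaf of Nekrasov and Okounkov. Every class is confined in each of the following cases:
\begin{enumerate}
\item $X$ is toric and $T$ is the dense torus;
\item $-K_X$ is positive on all complete curves, and $T$ is arbitrary;
\item $K_X\cong\cO_X\otimes\kappa$ for a nontrivial character $\kappa$ of $T$;
\item $X$ is a vector bundle over a curve or a surface, or a bundle $\bP(L\oplus\cO)$ over a surface, and $T$ contains the scaling of the fibres.
\end{enumerate}
\end{thm}

The toric case, combined with the one-leg theorem of \cite{Sm,Zh}, gives the following.

\begin{thm}[See Theorem \ref{threeleg}]
The three-leg vertex with any descendent is a linear combination, with coefficients in $\bK(z)$, of tensor products of three one-leg descendent vertices. The capped three-leg descendent vertex is a rational function of $z$.
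\end{thm}

For a class which is not confined, $i_*$ can lose information, and we do not prove that $Z_\beta^\tau$ itself is rational. An example is a Calabi--Yau threefold with a torus preserving the volume form. We also do not treat the symmetry $z\mapsto z^{-1}$.

\subsection{Strategy of the proof}
We vary the stability condition for pairs. This expresses \eqref{series} through finitely many moduli spaces of pairs and through stacks of semistable one-dimensional sheaves, which are periodic under tensoring with an ample line bundle. The plan goes back to \cite{Br,To} and is also followed in \cite{AJ,KM2}. We cross each wall by nonabelian localisation \cite{TW,HL}, as Karpov and Moreira \cite{KM1} do for quasi-smooth stacks. Two further ingredients are needed.

First, the intermediate stacks are not quasi-smooth, because $\Ext^3(F,F)=\Hom(F,F\otimes K_X)^\vee$ need not vanish. We make $\phi:F\to F\otimes K_X$ part of the data, and impose stability on the resulting sheaves on $Y$. These stacks carry a virtual structure sheaf given by a two-periodic Koszul complex, as in cosection localisation \cite{KL,OS} and in the theory of Calabi--Yau fourfolds \cite{OT}. On stable pairs $\phi$ vanishes and we recover the usual class. Wall-crossing for fourfold invariants is developed in \cite{BKLT}. We do not use it, and prove the formula that we need directly.

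Second, the wall-crossing terms must be of bounded complexity as $n$ grows. The twist by $\det\chi(F)^{-1}$ cancels the only unbounded factor in them. What remains is an operator on descendents which does not depend on $n$. We then show that descendents are exponential polynomials in the twisting parameters, and sum geometric series.

\subsection{Outline of the paper}
Section two introduces pairs on $Y$, their stability conditions and their obstruction theories. Section three constructs the virtual structure sheaves, and section four proves the localisation formulas. Section five contains the wall-crossing formula and the analysis of twisting. Section six proves the three theorems.

\section{\textbf{Stable pairs and Higgs pairs}}

\subsection{Definitions}\label{defs}
Choose a smooth projective equivariant compactification $\overline X$ of $X$, and let $\overline Y\supset Y$ be the projective completion of $K_{\overline X}$. Choose a linearised very ample line bundle $H$ on $\overline X$ whose pullback, twisted by the divisor at infinity, is very ample on $\overline Y$. This polarisation restricts to $H$ on $Y$.

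All our one-dimensional sheaves have proper support in $X$ or $Y$, and we regard them as sheaves on $\overline X$ or $\overline Y$. The class of such a sheaf is the pair $\alpha=(\beta,n)$ of its curve class and its Euler characteristic. Its slope is $\mu(\alpha)=n/\deg\beta$. There are finitely many effective $\beta$ of each degree.

We denote by $\psi^a$ the Adams operations, with $\psi^{-1}$ the dual, and we put $\Lambda(W)=\sum_j(-1)^j\wedge^jW$.

\begin{defn}\label{descendent}
A \textbf{descendent} in sheaves $F_0,\dots,F_k$ on $X$ is a polynomial over $\bK$ in the classes
\begin{equation}\label{generators}
\psi^a\chi\big(\gamma\,\psi^{a_1}(F_{i_1})\cdots\psi^{a_r}(F_{i_r})\big),\qquad
\det\chi(\gamma F_i^\vee F_j),\qquad \det\chi(\gamma_0F_i).
\end{equation}
Here $a,a_1,\dots,a_r$ are nonzero integers, $r\geq1$, $\gamma,\gamma_0\in K_T(\overline X)$ and $\rk\gamma_0=0$.
\end{defn}

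A descendent is a formal expression, which can be evaluated on flat families of any classes. Every class in $K_T(X)$ extends to $\overline X$, so the insertions of the introduction are descendents.

A sheaf on $Y$ is the same as a sheaf $F$ on $X$ with a map $\phi:F\to F\otimes K_X$. We evaluate descendents on the underlying sheaf $F$. A \textbf{Higgs pair} is a pure one-dimensional sheaf $F$ on $Y$, possibly zero, with a section $s$ such that $\phi s=0$.

\subsection{Stability conditions}
For $t\ge0$ and a sheaf $E$ of class $(\beta,n)$, put $\theta_t(E)=n-t\deg\beta$.

\begin{defn}
A Higgs pair is \textbf{$t$-semistable} if $\theta_t\le0$ on all subsheaves of $F$ and $\theta_t\ge0$ on all quotients of $\coker s$. Subsheaves and quotients are taken on $Y$.
\end{defn}

Let $\fP^t_\alpha$ be the stack of $t$-semistable Higgs pairs of class $\alpha$, and $\fM_\alpha$ the stack of slope semistable sheaves of class $\alpha$ on $Y$. From now on we fix $d$ and consider only classes of degree at most $d$.

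The signs in the definition can change only when $t$ crosses $\frac1{d!}\bZ$. We call these points \textbf{walls}, and write $t+$ and $t-$ for parameters just above and below a wall $t$. Then $\fP_\alpha^{t-}\subset\fP_\alpha^t$ is the locus where $F$ has no nonzero subsheaf with $\theta_t=0$. Likewise $\fP_\alpha^{t+}\subset\fP_\alpha^t$ is the locus where $\coker s$ has no nonzero quotient with $\theta_t=0$.

The following facts come from the additivity of $\theta_t$.
\begin{itemize}
\item Let $(F,s)$ be $t$-semistable. A subsheaf $F''\subset F$ with $\theta_t(F'')=0$ is semistable, and $(F/F'',s)$ is $t$-semistable. A quotient $F''$ of $\coker s$ with $\theta_t(F'')=0$ is semistable, and $(\ker(F\to F''),s)$ is $t$-semistable.
\item For $F''\neq0$, the pair $(F'\oplus F'',(s,0))$ is $t$-semistable if and only if $(F',s)$ is $t$-semistable and $F''$ is semistable of slope $t$.
\end{itemize}

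\begin{lem}\label{bounds}
\begin{enumerate}
\item For fixed $t$, only finitely many $\fP^t_\alpha$ are nonempty.
\item For fixed $\alpha$ and $t\gg0$, the $t$-semistable Higgs pairs are exactly the stable pairs on $X$, with $\phi=0$.
\item There is a rational $t_0>0$, not a wall, such that $H^1(\coker s\otimes K_X)=0$ for all $t$-semistable pairs with $t\ge t_0$.
\end{enumerate}
\end{lem}

\begin{proof}
The image of $s$ is the structure sheaf of a curve of degree at most $d$. By the genus bound its Euler characteristic is at least $-c$, where $c$ depends only on $d$. Hence
\[
-c+t\deg(\coker s)\le n\le t\deg\beta .
\]
This proves (1), and shows that $\coker s$ is zero-dimensional for $t>n+c$. Then $\phi=0$, because $\phi$ factors through $\coker s$ and $F$ is pure. Conversely, stable pairs of class $\alpha$ form a bounded family, so they are $t$-semistable for large $t$. This proves (2).

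Semistable sheaves of degree at most $d$ on $\overline Y$ are bounded up to twisting by the polarisation. So $H^1(E\otimes K_X)=0$ for all such $E$ of slope at least some $t_0$. All Harder--Narasimhan slopes of $\coker s$ are at least $t$, which proves (3).
\end{proof}

We use the following form of the GIT construction of these moduli spaces.

\begin{prop}[\cite{Si,LP,Wa}]\label{GIT}
Let $t$ be rational and $b\gg0$. Let $R$ be the scheme parametrising objects of $\fP^t_\alpha$, or of $\fM_\alpha$, with an isomorphism $V\cong H^0(F\otimes H^b)$ from a fixed vector space $V$. Then the stack is $[R/GL(V)]$, and $R$ has a good quotient $M$. The scheme $M$ has a $T$-linearised ample line bundle, and $M_{\mathrm{red}}$ is proper over $\Chow_\beta(Y)$.
\end{prop}

Indeed, put $\delta=t\deg\beta-n$. For $\delta>0$ our condition is $\delta$-semistability of the pair $\cO_{\overline Y}\to F$, and \cite{LP,Wa} construct a projective GIT quotient. The condition $\phi s=0$ is closed, and having support in $Y$ is an open condition on the cycle. For $\delta=0$ the condition is that $F$ be semistable. The centre of $GL(V)$ then scales $s$, and the quotient is that of \cite{Si}. For $\delta<0$ the stack is empty.

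Taking invariants and pushing forward defines $\pi_*$, with values in $G_T(\Chow(Y))$, on each of these stacks. Adding cycles defines it on their products. By d\'evissage, only the maps on reduced schemes matter here.

\subsection{Obstruction theories}
An \textbf{obstruction theory} on a stack $\cX$ will mean an equivariant perfect complex $\bT$ of amplitude $[-1,2]$, with a map $\bT^\vee\to\bL_\cX$ whose cone has cohomology in degrees at most $-2$. We put
\[
\cN(\cX)=\Spec_\cX\Sym\mathcal H^2(\bT).
\]

The stack $\mathfrak S$ of pure one-dimensional sheaves on $X$ has the obstruction theory $\RHom(F,F)[1]$, coming from its derived enhancement. By Serre duality, $\cN(\mathfrak S)$ is the stack of pure one-dimensional sheaves on $Y$.

Let $\mathfrak X$ be the stack of pairs $(F,s)$ on $X$ with $F$ pure and $H^1(\coker s\otimes K_X)=0$. This is an open condition. Let $I=[\cO_{\overline X}\to F]$, in degrees $0$ and $1$. Its determinant is canonically trivial.

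\begin{prop}\label{obstruction}
\begin{enumerate}
\item The traceless complex $\bT=\RHom(I,I)_0[1]$ is an obstruction theory on $\mathfrak X$.
\item $\cN(\mathfrak X)$ is the stack of Higgs pairs whose underlying pair lies in $\mathfrak X$.
\item Along direct sums $I=I'\oplus F''[-1]$, the part of this obstruction theory of weight zero for the scaling of $F''$ is the sum of the obstruction theories of $\mathfrak X$ and $\mathfrak S$.
\end{enumerate}
\end{prop}

\begin{proof}
We have $\mathcal Ext^j(F,\cO)=0$ for $j\le1$, also in flat families. So for two families $I_1,I_2$ over an affine base and a line bundle $L$,
\begin{equation}\label{chainmaps}
\Ext^{<0}(I_1,I_2\otimes L)=0,\qquad \Hom(I_1,I_2\otimes L)=\{\text{chain maps}\}.
\end{equation}
With Serre duality this gives the amplitude of $\bT$. It also shows that $\cN(\mathfrak X)$ parametrises traceless chain maps $(\omega,\phi):I\to I\otimes K_{\overline X}$. The trace is $\omega$, as one sees away from the support of $F$. So $\omega=0$ and $\phi s=0$, which is (2).

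The complex $\bT$ is the tangent complex of the derived stack of perfect complexes with trivialised determinant \cite{STV}. For (1) it therefore suffices to show that $\mathfrak X$ is \'etale over the truncation of that stack. For stable pairs this is proved in \cite{PT1}. By \eqref{chainmaps}, we need only show that a deformation $I_A$ of $I$ with trivialised determinant, over an Artinian local ring $A$, comes from a pair.

Let $Z$ be the support of $F$ and $Q=\coker s$. The local cohomology sheaves of $\cO$ along $Z$ vanish in degrees $0$ and $1$. Hence $\Ext^j_Z(\mathcal H^0(I),\cO)=0$ for $j\le1$. Also
\[
\Ext^j_Z(Q[-1],\cO)=H^{2-j}(Q\otimes K_X)^\vee=0\qquad(j\le1).
\]
So $\Ext_Z^{\le1}(I,\cO)=0$, and filtering $A$ gives $\Ext_Z^{\le1}(I_A,\cO_{\overline X\times\Spec A})=0$. Away from $Z$ we have $I_A\cong\det I_A\cong\cO$. This isomorphism therefore extends uniquely to a map $I_A\to\cO$. Its cone restricts to the sheaf $F$ over the closed point, so it is an $A$-flat sheaf $F_A$. Thus $I_A\cong[\cO\to F_A]$.

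For (3), consider the map of derived stacks
\[
(I',F'')\longmapsto(I'\oplus F''[-1])\otimes\det F''.
\]
It preserves the triviality of the determinant, and on truncations it is the direct sum. Its differential is the natural map
\[
\RHom(I',I')_0\oplus\RHom(F'',F'')\longrightarrow\RHom(I,I)/R\Gamma(\cO),
\]
which is an isomorphism onto the part of weight zero. Compatibility with the maps to the cotangent complexes follows by functoriality.
\end{proof}

Thus $\fM_\alpha$ is open in $\cN(\mathfrak S)$, and $\fP^t_\alpha$ is open in $\cN(\mathfrak X)$ for $t\ge t_0$. On stable pairs $\mathcal H^2(\bT)=0$. So for $t\gg0$ the stack $\fP^t_\alpha$ is the scheme $P_n(X,\beta)$, and $\bT$ is its usual obstruction theory.

\section{\textbf{Virtual structure sheaves}}

\subsection{Definition}
Let $\cX=[R/G]$, where $G$ is connected reductive and $R$ is quasi-projective with a $(G\times T)$-linearised ample line bundle. Bounded open substacks of $\mathfrak S$ and $\mathfrak X$, and their products, have this form. All bundles and maps below are equivariant. Resolve an obstruction theory by vector bundles:
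\[
\bT=[E^{-1}\to E^0\to E^1\xrightarrow{\ r\ }E^2].
\]
Dropping $E^2$ leaves a perfect obstruction theory. The preimage of the intrinsic normal cone is a closed cone $C\subset E^1$, see \cite{BF}, and \cite{AP} for Artin stacks. The map $r$ vanishes on $C$, because in any local chart the composite from $(E^2)^\vee$ through $(E^1)^\vee$ to the conormal sheaf is zero.

On $C\times_\cX(E^2)^\vee$ we have tautological sections $v$ of $E^1$ and $\phi$ of $(E^2)^\vee$. Consider
\begin{equation}\label{koszul}
\mathcal K=\big(\wedge^\bullet(E^1)^\vee,\ \iota_v+(r^\vee\phi)\wedge\big).
\end{equation}
The differential squares to $\langle\phi,rv\rangle=0$, so $\mathcal K$ is a two-periodic complex. Its cohomology is killed by the components of $v$ and of $r^\vee\phi$. These equations cut out $\cN(\cX)$. We define
\[
\cO_{\vir}=(-1)^{\rk E^2}\det E^2\otimes\big(\mathcal H^{\mathrm{even}}(\mathcal K)-\mathcal H^{\mathrm{odd}}(\mathcal K)\big)\in G_T(\cN(\cX)).
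\]
This is the two-periodic form of a cosection localised class \cite{KL,OS}.

We use the equivariant Jouanolou trick, which was applied to wall-crossing in \cite{KLT}. There is an equivariant torsor $p:\widetilde R\to R$ under a vector bundle with $\widetilde R$ affine. To construct it, blow up the boundary of a projective closure of $R$. This gives an equivariant affine morphism $R\to\bP(W)$, along which we pull back the variety of rank one idempotents of $W$. The map $p^*$ is an isomorphism on equivariant $G$-theory \cite{Th1}. On $\widetilde R$, equivariant vector bundles are projective objects.

\begin{lem}\label{independence}
The class $\cO_{\vir}$ is independent of the resolution. It is compatible with open restrictions and products, and it is the usual virtual structure sheaf if $\mathcal H^2(\bT)=0$.
\end{lem}

\begin{proof}
Only the first claim needs proof, and we may pull back to $\widetilde R$. There, two resolutions become isomorphic after adding complexes $[W=W]$ in degrees between $-1$ and $2$. The isomorphism lifts the identity of $\bT$, so it identifies the cones.

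A summand in degrees $(-1,0)$ changes nothing. A summand in degrees $(0,1)$ replaces $C$ by $C\times W$, and tensors $\mathcal K$ with the Koszul resolution of the zero section of $W$. A summand in degrees $(1,2)$ leaves $C$ unchanged, and tensors $\mathcal K$ with $(\wedge^\bullet W^\vee,\phi\wedge)$ on the total space of $W^\vee$. This complex resolves $\det W^\vee$ on the zero section, placed in degree $\rk W$. The prefactor cancels it.
\end{proof}

We obtain classes $\cO_{\vir}$ on $\fM_\alpha$, on $\fP^t_\alpha$ for $t\ge t_0$, and on their products.

\subsection{Global Kuranishi charts}
Let $q:\widetilde R\to\cX$ be the projection. By projectivity, the map $\Omega_q[-1]\to q^*\bL_\cX$ lifts uniquely to $q^*\bT^\vee$. The cone $\mathbb E$ of the lift is the dual of a $(G\times T)$-equivariant obstruction theory on $\widetilde R$. It has amplitude $[-2,0]$, and
\begin{equation}\label{Eclass}
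\mathbb E^\vee=\bT+\fg+T_p\quad\text{in $K$-theory.}
\end{equation}
This construction changes neither $E^1$, $E^2$ nor the cone. So the virtual structure sheaf of $\mathbb E$ is the pullback of $\cO_{\vir}$.

\begin{lem}\label{kuranishi}
There are a smooth affine $(G\times T)$-scheme $A$, bundles $E^1,E^2$ on $A$, a section $f$ of $E^1$ and a map $r:E^1\to E^2$ with the following properties. We have $rf=0$, the zero scheme of $f$ is $\widetilde R$, and the obstruction theory is
\[
\mathbb E^\vee=[T_A\xrightarrow{df}E^1\xrightarrow{r}E^2]\big|_{\widetilde R}.
\]
Its virtual structure sheaf may be computed from the complex \eqref{koszul} on the smooth total space of $(E^2)^\vee$ over $A$, with $v=f$.
\end{lem}

\begin{proof}
Write $\mathbb E=[E_2\to E_1\to E_0]$. Each $E_j$ is a summand of the trivial bundle attached to a representation, so it is pulled back from a smooth affine scheme of idempotent matrices. Hence $\widetilde R$ has a closed embedding in a smooth affine $A$ to which the $E_j$ extend. Let $J$ be its ideal. We shrink $A$ to invariant affine neighbourhoods of $\widetilde R$ as needed.

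The obstruction theory is represented by a chain map from $\mathbb E$ to $[J/J^2\to\Omega_A|_{\widetilde R}]$. After adding a summand $[W=W]$, with $W$ a representation, we may assume that $E_1\to J/J^2$ is onto. Then $E_0\to\Omega_A|_{\widetilde R}$ is onto. Its kernel $K$ lifts to $\ker(E_1\to J/J^2)$, because the chain map is bijective on $\mathcal H^0$ and surjective on $\mathcal H^{-1}$. Dividing by $[K=K]$, we get $E_0=\Omega_A|_{\widetilde R}$. All the bundles still extend to $A$.

Lift $E_1\to J/J^2$ to a surjection $f:E_1\to J$, and extend $E_2\to E_1$ to $A$. The composite lands in $J^2=f(JE_1)$. By projectivity we can change $E_2\to E_1$ by a map into $JE_1$ so that the composite vanishes. Now take $E^j=E_j^\vee$.

For this resolution, $C$ is the normal cone of $\widetilde R$ in $A$. On the deformation to the normal cone, with parameter $\epsilon$, form the complex \eqref{koszul} with $v=f/\epsilon$. Its cohomology lives on $\cN(\widetilde R)\times\mathbb A^1$. Its class therefore has the same restriction to $\epsilon=0$ and to $\epsilon=1$.
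\end{proof}

Here and below we use that the class of a two-periodic complex of vector bundles commutes with restriction along a regular embedding. This follows from the two spectral sequences for its tensor product with a finite resolution of the structure sheaf.

\section{\textbf{Nonabelian localisation}}

\subsection{The localisation map}
Let $\lambda$ be a cocharacter of $G$ with centraliser $G_\lambda$, and let $\Gamma=G_\lambda\times T$. Let $N$ be a quasi-projective $\Gamma$-scheme with a linearised ample line bundle, and let $\iota:N^\lambda\to N$ be the fixed locus. Superscripts $\mathrm f$ and $\mathrm m$ denote the parts of zero and nonzero $\lambda$-weight.

The group $G_\Gamma(N^\lambda)$ is graded by $\lambda$-weights. We complete it by allowing infinite sums whose weights are bounded above. If $W=W^{\mathrm m}$, then $\Lambda(W)$ is invertible on the completion. Choose a closed embedding of $N$ in a smooth $\Gamma$-scheme $U$, and define
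\[
\loc_\lambda(\xi)=\frac{\xi|_{U^\lambda}}{\Lambda((T_U^{\mathrm m})^\vee)},\qquad\xi\in G_\Gamma(N),
\]
using the derived restriction.

\begin{lem}\label{loc}
The map $\loc_\lambda$ is independent of $U$. It commutes with open restrictions and with multiplication by vector bundles. For a torsor $p$ under a vector bundle,
\[
\loc_\lambda(p^*\xi)=p^*\loc_\lambda(\xi)\big/\Lambda((T_p^{\mathrm m})^\vee).
\]
\end{lem}

\begin{proof}
The map is $R(\Gamma)$-linear and commutes with open restrictions. The self-intersection formula gives $\loc_\lambda\circ\,\iota_*=\mathrm{id}$.

Embed $N$ in $\bP(W)$, and let $W=\bigoplus W_a$ be the weight decomposition. Let $\ell=\cO(-1)$. Where two coordinates $x_a\in W_a$ and $x_b\in W_b$ are nonzero, both $\Lambda(\ell W_a^\vee)$ and $\Lambda(\ell W_b^\vee)$ vanish. So does their resultant with respect to $\ell$, which is a unit times $\Lambda(W_aW_b^\vee)$. Such open sets, with $a\ne b$, cover $N\setminus N^\lambda$. By the localisation sequence, a product of these resultants multiplies $G_\Gamma(N)$ into the image of $\iota_*$. This product is invertible on the completion.

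It therefore suffices to check the remaining claims for $\xi=\iota_*\eta$. Only the last is not immediate. It holds because $p^{-1}(N^\lambda)$ is the total space of $T_p^{\mathrm m}$ over its fixed locus.
\end{proof}

\subsection{Virtual localisation}
Let $\cX=[R/G]$ be as in Section three. The fixed part $\bT^{\mathrm f}$ is an obstruction theory on $\cX^\lambda=[R^\lambda/G_\lambda]$, and $\cN(\cX^\lambda)$ is the fixed locus in $\cN(\cX)$. The next formula is a version of \cite{GP}. For Deligne--Mumford stacks with a cosection, compare \cite{KS}.

\begin{prop}\label{virloc}
We have
\[
\Lambda((\fg^{\mathrm m})^\vee)\,\loc_\lambda(\cO_{\vir})=\cO_{\vir,\cX^\lambda}\big/\Lambda((\bT^{\mathrm m})^\vee).
\]
\end{prop}

\begin{proof}
Use the chart of Lemma \ref{kuranishi}, and let $U$ be the total space of $(E^2)^\vee$ over $A$. The fixed part of the chart is a chart for $\widetilde R^\lambda$ and its fixed obstruction theory. On $U^\lambda$ the invariant sections $f$ and $r^\vee\phi$ have no moving components. Hence
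\[
\mathcal K|_{U^\lambda}=\mathcal K^{\mathrm f}\otimes\wedge^\bullet(E^{1,\mathrm m})^\vee,
\]
where $\mathcal K^{\mathrm f}$ is the complex of the fixed chart and the second factor has zero differential. We also have
\[
T_U^{\mathrm m}=T_A^{\mathrm m}+(E^{2,\mathrm m})^\vee,\qquad
\frac{(-1)^{\rk E^{2,\mathrm m}}\det E^{2,\mathrm m}}{\Lambda(E^{2,\mathrm m})}=\frac1{\Lambda((E^{2,\mathrm m})^\vee)}.
\]
Therefore $\loc_\lambda(p^*\cO_{\vir})=p^*\cO_{\vir,\cX^\lambda}/\Lambda(\mathbb E^{\mathrm m})$. Now apply \eqref{Eclass} and Lemma \ref{loc}. The map $\widetilde R^\lambda\to R^\lambda$ is again a torsor under a vector bundle, so we may cancel $p^*$.
\end{proof}

\subsection{Unstable strata}
Suppose that $G=GL(V)\times G'$, and that $R$ has a quasi-projective good quotient $M$ with a $T$-linearised ample line bundle. Let $\rho=\det^{\pm1}$, a character of $GL(V)$. For a cocharacter $\lambda$ of $GL(V)$ with weight spaces $V_a$, put $|\lambda|^2=\sum a^2\dim V_a$.

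Given $x\in R$, consider the nontrivial $\lambda$ for which $\lim_{u\to0}\lambda(u)x$ exists. Let $R^{ss}$ be the set of $x$ such that $\langle\rho,\lambda\rangle\le0$ for all of them. For any other $x$, a primitive $\lambda$ maximising $\langle\rho,\lambda\rangle/|\lambda|$ is called optimal \cite{Ke}. Let $R_\lambda\subset R^\lambda$ be the open subscheme where $\lambda$ is optimal.

The following is the nonabelian localisation theorem of \cite{TW,HL}, applied to coherent sheaves on a singular scheme. In it, $\pi_*$ is the derived pushforward to $M$ followed by taking invariants under $G$ or $G_\lambda$.

\begin{prop}\label{nonab}
For $\xi\in G_{G\times T}(R)$,
\[
\pi_*\xi=\pi_*(\xi|_{R^{ss}})+\sum_\lambda\pi_*\Big(\big[\Lambda((\fg^{\mathrm m})^\vee)\loc_\lambda\xi\big]^{\mathrm f}\Big|_{R_\lambda}\Big).
\]
The sum is over the finitely many conjugacy classes of optimal cocharacters.
\end{prop}

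\begin{proof}
Embed $M$ as a closed subscheme of an invariant open subset $B$ of a projective space. Since $R$ is affine over $M$, it is a closed subscheme of the total space $A$ of $W\otimes\cO_B(k)$, for some representation $W$ of $G\times T$ and some $k$.

The Kempf--Hesselink stratification of $W$ \cite{Ke,Ho} stratifies $A\setminus A^{ss}$ by smooth strata $S=G\times_PA_\lambda^+$. Here $P$ is the parabolic subgroup of $\lambda$, and $A_\lambda^+\to A_\lambda$ is the attracting bundle. Since $R$ is closed, $R^{ss}=R\cap A^{ss}$ and $R_\lambda=R\cap A_\lambda$.

Regard a coherent sheaf on $R$ as a perfect complex $\mathcal E$ on $A$, and remove the strata one at a time. The local cohomology of $\mathcal E$ along $S$ has a filtration with associated graded
\[
\mathcal E|_S\otimes\det N_S\otimes\Sym N_S\,[-\rk N_S].
\]
Pushing forward from $[S/G]=[A^+_\lambda/P]$ to $[A_\lambda/G_\lambda]$ contributes the further factors $\Sym(T_A^{>0})^\vee$ and $\Lambda((\fg^{>0})^\vee)$. The bundles $N_S$ and $(T_A^{>0})^\vee$ have negative weights on $A_\lambda$, so only finitely many graded pieces have invariants. Those invariants are coherent on $A/\!/G$ and supported on $M$. Since $N_S|_{A_\lambda}=T_A^{<0}-\fg^{<0}$, the product of all the factors is $\Lambda((\fg^{\mathrm m})^\vee)\loc_\lambda\mathcal E$.
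\end{proof}

\section{\textbf{Wall-crossing operators}}

\subsection{Crossing one wall}
Let $\tau$ be a descendent in $F_0,\dots,F_k$, and let $t\ge t_0$. On
\[
\fP^t_{\alpha_0}\times\fM_{\alpha_1}\times\dots\times\fM_{\alpha_k},
\]
with universal sheaves $F_0,\dots,F_k$, define
\[
\langle\tau\rangle^t_{\alpha_0,\dots,\alpha_k}=\pi_*\big(\cO_{\vir}\otimes\det\chi(F_0)^{-1}\otimes\tau\big)\in G_T(\Chow(Y))_{\loc}.
\]

Introduce a further sheaf $F''=F_{k+1}$, with curve class $\beta''$. Let $\tau(u)$ be obtained from $\tau$ by the substitution $F_0\mapsto F_0+uF''$, where $u$ is a formal line bundle. Put
\[
\mathsf W=\chi\big((K_X-1)(1-F_0^\vee)F''\big),\qquad \mathsf D=\det\chi(F_0^\vee F'')^{-1},
\]
where $K_X$ stands for the canonical bundle of $\overline X$. We define the \textbf{wall-crossing operators} as the constant terms
\begin{equation}\label{operators}
\begin{aligned}
\mathcal W^+_{\beta''}\tau&=[u^0]\ \tau(u)\,\mathsf D\,\Lambda(u\mathsf W),\\
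\mathcal W^-_{\beta''}\tau&=[u^0]\ \tau(u)\,\mathsf D\,(-u)^{K_X\cdot\beta''}\det\mathsf W\ \Lambda(u^{-1}\mathsf W^\vee).
\end{aligned}
\end{equation}
Here $\Lambda(u\mathsf W)=\exp(-\sum_{j\ge1}u^j\psi^j\mathsf W/j)$, and the last factor of the second line is the corresponding series in $u^{-1}$.

By Riemann--Roch, $\rk\chi(\gamma F_i^\vee F_j)=0$ and $\rk\chi(\gamma_0F'')=c_1(\gamma_0)\cdot\beta''$. Hence $\tau(u)$ is a Laurent polynomial in $u$ whose expression depends only on $\tau$ and $\beta''$. So $\mathcal W^\pm_{\beta''}\tau$ are descendents in $F_0,\dots,F_{k+1}$, and \emph{they do not depend on the Euler characteristics of these sheaves}.

\begin{prop}\label{onewall}
Let $t>t_0$ be a wall, and write $\bm\alpha=(\alpha_1,\dots,\alpha_k)$. For either sign,
\[
\langle\tau\rangle^t_{\alpha,\bm\alpha}=\langle\tau\rangle^{t\pm}_{\alpha,\bm\alpha}
+\sum_{\alpha'+\alpha''=\alpha}(-1)^{n''}\big\langle\mathcal W^\pm_{\beta''}\tau\big\rangle^{t\pm}_{\alpha',\bm\alpha,\alpha''}.
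\]
The sum is over the nonzero classes $\alpha''=(\beta'',n'')$ of slope $t$.
\end{prop}

\begin{proof}
Apply Proposition \ref{nonab} to the product of the schemes of Proposition \ref{GIT}, with $GL(V)$ the group of the factor $\fP^t_\alpha$.

We first identify the strata. A cocharacter which has a limit at $(F,s)$ defines a filtration $F_{\ge a}$, with $s\in F_{\ge0}$, whose associated graded pair is $t$-semistable. Every such filtration arises in this way. For $a\ne0$ the graded piece is semistable of slope $t$. If $d_a$ is its degree, then $\dim V_a=(t+b)d_a$. For $\rho=\det$ we must therefore maximise
\[
\frac{\sum_a a\,d_a}{(\sum_a a^2d_a)^{1/2}}\le\Big(\sum_{a>0}d_a\Big)^{1/2}.
\]
The inequality is Cauchy--Schwarz. Equality holds exactly when one nonzero weight occurs and it is positive. So the optimal filtration puts the largest subsheaf $F''\subset F$ of slope $t$ in weight $1$, and $F/F''$ in weight $0$. For $\rho=\det^{-1}$, it puts the largest quotient $F''$ of $\coker s$ of slope $t$ in weight $-1$.

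Thus for $\rho=\det^{\mp1}$ the semistable locus is $\fP_\alpha^{t\pm}$, and the stacks $[R_\lambda/G_\lambda]$ together form the disjoint union of the products $\fP^{t\pm}_{\alpha'}\times\fM_{\alpha''}$. The other factors $\fM_{\alpha_j}$ are unchanged. Let $u$ record the weight for the scaling of $F''$. The completion used in $\loc_\lambda$ is the expansion at $u=0$ for $t+$, and at $u=\infty$ for $t-$.

By Propositions \ref{virloc} and \ref{obstruction}(3), each stratum contributes the product virtual structure sheaf divided by $\Lambda((\bT^{\mathrm m})^\vee)$. In $K$-theory $I=1-F_0-uF''$. Serre duality gives
\[
\bT^{\mathrm m}=u\,\mathsf a-u^{-1}\mathsf b^\vee,\qquad
\mathsf a=\chi((1-F_0^\vee)F''),\qquad\mathsf b=\mathsf a+\mathsf W,
\]
with $\rk\mathsf a=n''$ and $\rk\mathsf W=K_X\cdot\beta''$. The two expansions of $\Lambda(u\mathsf b)/\Lambda(u^{-1}\mathsf a^\vee)$, at $0$ and at $\infty$, are
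\[
(-u)^{n''}\det\mathsf a\ \Lambda(u\mathsf W),\qquad
(-u)^{n''+K_X\cdot\beta''}\det\mathsf b\ \Lambda(u^{-1}\mathsf W^\vee).
\]
The twist restricts to $\det\chi(F_0)^{-1}\otimes u^{-n''}\det\chi(F'')^{-1}$. Since $\det\mathsf a=\mathsf D\otimes\det\chi(F'')$, the factor $u^{n''}\det\chi(F'')$ cancels. Taking weight zero gives $(-1)^{n''}$ times \eqref{operators}.
\end{proof}

\subsection{Crossing all walls}
Write $\alpha_j=(\beta_j,n_j)$ and $\mu_j=\mu(\alpha_j)$.

\begin{prop}\label{allwalls}
For $\alpha=(\beta,n)$, the coefficient of $(-z)^n$ in $i_*Z^\tau_\beta(z)$ is the finite sum
\begin{equation}\label{formula}
\sum_{k\geq0}\ \sum_{\epsilon\in\{\pm\}^k}\ \sum_{\alpha_0+\dots+\alpha_k=\alpha}\
\prod_{j=1}^k\big(-\epsilon_j(-1)^{n_j}\big)\,
\big\langle\mathcal W^{\epsilon_k}_{\beta_k}\cdots\mathcal W^{\epsilon_1}_{\beta_1}\tau\big\rangle^{t_0}_{\alpha_0,\dots,\alpha_k}.
\end{equation}
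Here $\beta_1,\dots,\beta_k$ are nonzero effective classes, and the slopes satisfy
\begin{equation}\label{cone}
\mu_j\ge\mu_{j+1}\ \text{ if }\epsilon_j=+,\qquad
\mu_j>\mu_{j+1}\ \text{ if }\epsilon_j=-,\qquad \mu_k>t_0 .
\end{equation}
\end{prop}

\begin{proof}
By Lemmas \ref{bounds}(2) and \ref{independence}, the coefficient is $\langle\tau\rangle^t_\alpha$ for large $t$. Subtracting the two formulas of Proposition \ref{onewall} gives
\[
\langle\tau\rangle^{t+}_{\alpha,\bm\alpha}-\langle\tau\rangle^{t-}_{\alpha,\bm\alpha}
=\sum_{\epsilon=\pm}\ \sum_{\mu(\alpha'')=t}-\epsilon(-1)^{n''}
\big\langle\mathcal W^\epsilon_{\beta''}\tau\big\rangle^{t\epsilon}_{\alpha-\alpha'',\bm\alpha,\alpha''}.
\]
Sum over the finitely many walls down to $t_0$. Each new term involves pairs of smaller degree, and we expand it in the same way. A term at $t+$ must still cross the wall $t$, while a term at $t-$ must not. This gives \eqref{cone}.
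\end{proof}

\textbf{Example.} Let $X$ be the resolved conifold, with $K_X=\kappa\neq1$, and let $\beta$ be the class of the zero section. Then $\fM_{(\beta,n)}=\mathbb A^1\times B\bC^*$, and its virtual structure sheaf has Euler characteristic $1/(1-\kappa)$. With $F_0=0$ we have $\mathcal W^+1=1$ and $\mathcal W^-1=\kappa^n$. For $n>t_0$, formula \eqref{formula} gives $(-1)^{n-1}(1+\kappa+\dots+\kappa^{n-1})$. This agrees with the direct computation on $P_n(X,\beta)=\bP^{n-1}$, where $\widehat\cO_{\vir}=(-\kappa)^{n-1}\Lambda(\kappa^{-1}\Omega^1)$.

\subsection{Twisting by the polarisation}
Fix a product
\[
\fB=\fP^{t}_{\alpha_0}\times\fM_{\alpha_1}\times\dots\times\fM_{\alpha_k}.
\]
The automorphism groups of its points are open subsets of affine spaces, hence connected. By a \textbf{symmetry} we mean a cocharacter of the stabiliser of a geometric point of $[\fB/T]$. It is \textbf{internal} if its image in $T$ is trivial.

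\begin{lem}\label{eigen}
Let $\cL$ be an equivariant line bundle on $\fB$. If every internal symmetry has weight zero on $\cL$, then $\prod_j(\cL-w_j)=0$ on $G_T(\fB)_{\loc}$ for some finite list of characters $w_j$ of $T$. If every symmetry has weight zero, then $\cL-1$ is nilpotent on $G_T(\fB)_{\loc}$.
\end{lem}

\begin{proof}
We use noetherian induction and the localisation sequence. It suffices to find, in each integral closed substack of $[\fB/T]$, a nonempty open substack on which the claim holds. Let $S$ be the geometric generic stabiliser, and $T'$ its image in $T$. A line bundle on which $S$ acts trivially is trivial on the generic gerbe, and hence on a nonempty open substack.

If $T'\ne T$, choose a character $w\ne1$ which is trivial on $T'$. Then $1-w$ kills the $G$-theory of an open substack, so its localisation is zero.

If $T'=T$, then the kernel of $S\to T$ is connected, so it acts trivially on $\cL$. Thus $S$ acts through a character $w$ of $T$, and $\cL\cong w$ on an open substack. Under the second hypothesis $w=1$, since every cocharacter of $T$ has a multiple which lifts to $S$.
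\end{proof}

A function from $\bZ^k$ to a $\bK$-vector space is an \textbf{exponential polynomial} if it is a finite sum of terms $w_1^{m_1}\cdots w_k^{m_k}P(m)\,v$. Here the $w_j$ are characters of $T$, $P$ is a polynomial and $v$ is a vector. Put $d_j=\deg\beta_j$ and $\alpha_j(m)=(\beta_j,n_j+m_jd_j)$.

\begin{prop}\label{exppoly}
For every descendent $\tau$, the function
\[
m\longmapsto\langle\tau\rangle^{t}_{\alpha_0,\alpha_1(m),\dots,\alpha_k(m)}
\]
is an exponential polynomial.
\end{prop}

\begin{proof}
Tensoring with $H^{m_j}$ identifies $\fM_{\alpha_j}$ with $\fM_{\alpha_j(m)}$. It preserves the obstruction theory and the cycle. So it suffices to show that each class in \eqref{generators}, evaluated on $F_0,H^{m_1}F_1,\dots,H^{m_k}F_k$, is an exponential polynomial with values in operators on $G_T(\fB)_{\loc}$.

The Koszul complex of the sections of $H$ gives a relation
\begin{equation}\label{relation}
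\prod_{j=1}^N(H-w_j)=0\quad\text{in }K_T(\overline X).
\end{equation}
A class of the first type in \eqref{generators} becomes $\psi^a\chi(H^\ell\mathcal G)$, where $\mathcal G$ is fixed and $\ell$ is an integral linear form in $m$. By \eqref{relation} it satisfies a linear recursion in $\ell$ with roots $w_j^a$. So it is an exponential polynomial.

The other classes become $\cL(\ell)=\det\chi(H^\ell\mathcal G)$, with $\mathcal G=\gamma F_i^\vee F_j$ or $\mathcal G=\gamma_0F_i$. Let $\Delta$ be the difference operator in $\ell$, and $r(\ell)=\rk\chi(H^\ell\mathcal G)$. Taking ranks in the recursion gives $\Delta^Nr=0$. Taking determinants shows that $\Delta^N\cL(\ell)$ is a product of fixed characters raised to the powers $r(\ell),\dots,r(\ell+N)$. Hence $\Delta^{2N}\cL$ is trivial, and Newton's formula gives
\begin{equation}\label{newton}
\cL(\ell)=\bigotimes_{j<2N}\cL_j^{\binom{\ell}{j}},\qquad\cL_j=\det\chi\big((H-1)^j\mathcal G\big).
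\end{equation}

By $\bC^*$-equivariant Riemann--Roch, the weight of a symmetry on $\cL_j$ is the integral over $\overline X$ of the degree four part of
\begin{equation}\label{RR}
(e^{c_1(H)}-1)^j\,\ch(\mathcal G)\,\mathrm{td}(\overline X).
\end{equation}
The equivariant Chern character of $F_i$ begins in degree two, with the cycle $[F_i]$. So $\ch(\mathcal G)$ begins in degree at least three, and the weight is zero for $j\ge2$. For $j=1$ it is either zero or $\int c_1(H)c_1(\gamma_0)[F_i]$. For an internal symmetry these three classes are nonequivariant, so the integral vanishes for dimension reasons.

By Lemma \ref{eigen}, $\cL_1^\ell$ is an exponential polynomial, and $\cL_j$ is unipotent for $j\ge2$. So the factors of \eqref{newton} with $j\geq2$ are polynomial in $\ell$.
\end{proof}

\section{\textbf{Rationality of the descendent series}}

\subsection{The main theorem}

\begin{thm}\label{main}
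Let $X$ be a smooth quasi-projective threefold with an action of a torus $T$. For every class $\beta$ and every descendent $\tau$ there is a finite product $D(z)$ of factors $1-wz^e$, with $w$ a character of $T$ and $1\le e\le\deg\beta$, such that
\[
D(z)\,i_*Z_\beta^\tau(z)\in G_T(\Chow_\beta(Y))_{\loc}[z^{\pm1}].
\]
\end{thm}

\begin{proof}
Take $d=\deg\beta$. Multiply \eqref{formula} by $(-z)^n$ and sum over $n$. For $j\geq 1$ write $n_j=\nu_j+m_jd_j$ with $0\le\nu_j<d_j$. There are finitely many choices of $k$, $\epsilon$, the $\beta_j$ and the $\nu_j$. By Lemma \ref{bounds}(1) there are finitely many choices of $\alpha_0$. Fix all of them.

The descendent in \eqref{formula} is then fixed. By Proposition \ref{exppoly}, the corresponding part of the series is a signed power of $z$ times
\[
\sum_m z^{m_1d_1+\dots+m_kd_k}\,\Phi(m),
\]
with $\Phi$ an exponential polynomial. Since $\mu_j=m_j+\nu_j/d_j$, the conditions \eqref{cone} take the form $m_j-m_{j+1}\ge c_j$ for $1\le j\le k$. Here the $c_j$ are integers and $m_{k+1}=0$.

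The integers $l_j=m_j-m_{j+1}-c_j$ thus range independently over $\bZ_{\ge0}$. In these coordinates the series is a finite combination, with Laurent polynomial coefficients, of products
\[
\prod_{j=1}^k\ \sum_{l_j\ge0}l_j^{a_j}\big(w_jz^{d_1+\dots+d_j}\big)^{l_j}.
\]
The $j$th factor is rational with denominator $(1-w_jz^{d_1+\dots+d_j})^{a_j+1}$.
\end{proof}

\textbf{Remark.} The twist in \eqref{series} cannot be dropped. On the resolved conifold with its dense torus, the highest power of $\kappa$ in $\chi(\bP^{n-1},\cO_{\vir})$ has coefficient $\pm\chi(\bP^{n-1},K_{\bP^{n-1}}^{-1})$. Its degree in the tangent weight of the curve grows quadratically with $n$. This is impossible for the coefficients of a rational function.

\subsection{The main theorem for confined classes}

\begin{thm}\label{confined}
If $\beta$ is confined, then Theorem \ref{main} holds for $Z_\beta^\tau(z)$ itself. If moreover $\Chow_\beta(X)^T$ is proper, then
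\[
\sum_n(-z)^n\chi\big(P_n(X,\beta),\widehat\cO_{\vir}\otimes\tau\big)\in\bK(z).
\]
Every class is confined in the cases (1)--(4) of Theorem \ref{introB}.
\end{thm}

\begin{proof}
The complement of $\Chow_\beta(X)$ in $\Chow_\beta(Y)$ has no fixed points. So $i_*$ is an isomorphism after localisation, by Thomason's theorem \cite{Th2}. This proves the first two claims.

The components of an invariant cycle are invariant. Let $C'\subset Y$ be a complete integral invariant curve outside the zero section. It is finite over its image $C\subset X$. Its normalisation carries a nonzero section of the pullback of $K_X$, so $K_X\cdot C\ge0$. This excludes case (2).

In case (3), $Y=X\times\mathbb A^1$ and the second coordinate is a nonzero constant on $C'$. This contradicts invariance.

A subtorus which fixes $C$ pointwise also fixes $C'$ pointwise, so it acts trivially on $K_X|_C$. In case (1), the two-dimensional subtorus fixing $C$ acts nontrivially on the determinant of the normal bundle, a contradiction. In case (4), either $C$ is a fibre $\bP^1$ and $K_X\cdot C=-2$, or the scaling fixes $C$ pointwise and acts nontrivially on $K_X|_C$.
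\end{proof}

The same argument shows that $\beta$ is confined whenever all of its effective summands have positive anticanonical degree. These are the classes considered in \cite{AJ,KM2}.

\subsection{The symmetrised virtual structure sheaf}
Let $L_1,L_2$ be equivariant line bundles with $L_1\otimes L_2=K_X$. Up to a sign and a power of $z$ depending on $\beta$, the series of \cite{NO} is obtained by replacing $\widehat\cO_{\vir}$ in \eqref{series} with
\[
\widetilde\cO_{\vir}=\cO_{\vir}\otimes\big(K_{\vir}\otimes\det\chi((L_1-L_2)F)\big)^{1/2}.
\]
Since $\bT=\chi(F)-\chi(K_XF)^\vee-\chi(F^\vee F)$, we have
\[
\begin{aligned}
\widetilde\cO_{\vir}&=\widehat\cO_{\vir}\otimes\det\chi((1-L_2)F)\otimes\cJ^{1/2},\\
\cJ&=\det\chi(F^\vee F)\otimes\det\chi\big((1-L_1)(1-L_2)F\big)^{-1}.
\end{aligned}
\]
We pass to a cover of $T$ on which all characters have square roots. On a fixed component, $\cJ$ is a character $w$ times a unipotent class, and $\cJ^{1/2}$ is $w^{1/2}$ times the binomial series of that class.

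\begin{prop}\label{NOtwist}
Theorems \ref{main} and \ref{confined} hold with $\widetilde\cO_{\vir}$ in place of $\widehat\cO_{\vir}$.
\end{prop}

\begin{proof}
Absorb $\det\chi((1-L_2)F)$ into $\tau$. The line bundle $\cJ$ is a descendent, and it acquires no power of $u$ under $F\mapsto F+uF''$. So a polynomial in $\cJ$ passes through the operators \eqref{operators}. In \eqref{formula} it is evaluated on $F_0+\sum_jH^{m_j}F_j$, over one of finitely many stacks $\fB$.

There $\cJ$ is a product of line bundles \eqref{newton} for which $\ch(\mathcal G)$ begins in degree four. By \eqref{RR} and Lemma \ref{eigen}, each $\cL_0$ satisfies a polynomial equation whose roots are characters, and each $\cL_j$ with $j\ge1$ is unipotent. These are finitely many commuting operators. Hence there is one polynomial $P$, whose roots are characters, such that $P(\cJ)$ acts by zero for all these $\fB$ and all $m$. Consequently
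\[
i_*Z_\beta^{\tau P(\cJ)\cJ^a}(z)=0\qquad\text{for all }a\ge0.
\]

Choose a polynomial $g(x)$ agreeing with $x^{1/2}$ at the roots of $P$, to the order of their multiplicities. On each $P_n(X,\beta)$ we can write $\cJ^{1/2}=g_n(\cJ)$, for an interpolating polynomial with $g_n\equiv g$ modulo $P$. So the pushforward of the series defined by $\widetilde\cO_{\vir}$ is $i_*Z_\beta^{\tau g(\cJ)}(z)$, and the theorems apply to it.
\end{proof}

\subsection{The three-leg vertex}
Let $X\subset(\bP^1)^3$ be the open set of points with at most one infinite coordinate, and let $T=(\bC^*)^3$. Its fixed points are $0,\infty_1,\infty_2,\infty_3$, and its complete invariant curves are the three axes. Fix degrees $d_1,d_2,d_3$ along the axes. A $T$-fixed stable pair determines partitions $\bm\lambda=(\lambda_1,\lambda_2,\lambda_3)$ of these sizes.

A descendent at a fixed point is a polynomial in the Adams operations of the derived fibre of $F$ at that point. Let $\tau$ be a descendent at $0$. The \textbf{vertex} $\sV^\tau_{\bm\lambda}(z)$ is the contribution to the localisation formula for $\chi(Z^\tau_\beta)$ of the fixed pairs with partitions $\bm\lambda$ whose cokernel is supported at $0$. Using the classes of the fixed points as a basis, these series form a vector
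\[
\sV^\tau(z)\in\Big(\bigotimes_{j=1}^3K_T(\Hilb^{d_j}(\bC^2))_{\loc}\Big)((z)).
\]
Write $\sV_j^\tau$ for the vertex with only the $j$th leg.

For the polarisation of the Jordan quiver variety used in \cite{Zh}, the symmetrised sheaf on the quasimap space equals $\widehat\cO_{\vir}$, up to a tautological line bundle from the Hilbert scheme and a character whose exponent is affine in $n$. So $\sV^\tau_j$ is the bare vertex with descendents of \cite{Ok,Sm,Zh}, up to that line bundle, a constant and a rescaling of $z$. Let $\Psi_j(z)$ be the capping operator in our normalisation. The theorem of \cite{Sm,Zh} says that $\Psi_j\sV_j^\tau$ is rational in $z$ for every $\tau$. As in \cite{MOOP}, the \textbf{capped three-leg vertex} is obtained by capping each leg:
\[
(\Psi_1\otimes\Psi_2\otimes\Psi_3)\,\sV^\tau .
\]

\begin{thm}\label{threeleg}
There are descendents $\rho_{j,\eta}$ at $0$, indexed by the partitions $\eta$ of $d_j$, such that for every descendent $\tau$ at $0$,
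\begin{equation}\label{legs}
\sV^\tau(z)=\sum_{\bm\eta}c^\tau_{\bm\eta}(z)\ \sV_1^{\rho_{1,\eta_1}}\otimes\sV_2^{\rho_{2,\eta_2}}\otimes\sV_3^{\rho_{3,\eta_3}},\qquad c_{\bm\eta}^\tau(z)\in\bK(z).
\end{equation}
Consequently the capped three-leg descendent vertex is rational in $z$.
\end{thm}

\begin{proof}
Let $\sigma_j$ be descendents at $\infty_j$. The vertex formalism of \cite{PT2} factors the fixed loci and the virtual tangent characters over the four charts. The twist $\det\chi(F)^{-1}$ factors in the same way. Hence
\begin{equation}\label{gluing}
\chi\big(Z^{\tau\sigma_1\sigma_2\sigma_3}_\beta\big)=\sum_{\bm\lambda}\sV^\tau_{\bm\lambda}\prod_{j=1}^3\overline\sV_{j,\lambda_j}^{\,\sigma_j}.
\end{equation}
Here $\overline\sV_{j,\lambda}^{\,\sigma}=\sigma(\lambda)+O(z)$ counts the boxes at $\infty_j$, and $\sigma(\lambda)$ is the value of $\sigma$ on the $j$th axis thickened by $\lambda$.

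The derived fibre of this thickened axis, at either end, is a fixed nonzero factor times the character of $\lambda$. It therefore separates partitions. By interpolation, choose $\rho_{j,\eta}$ at $0$ and $\sigma_{j,\eta}$ at $\infty_j$ which take the value $\delta_{\eta\lambda}$ on it. The matrices $(\sV_{j,\lambda}^{\rho_{j,\eta}})$ and $(\overline\sV_{j,\lambda}^{\,\sigma_{j,\eta}})$ then have invertible diagonal leading terms. So they are invertible over $\bK((z))$, and \eqref{legs} holds with unique coefficients in $\bK((z))$.

Let $A_j$ be the matrix whose $(\eta,\nu)$ entry is the numerical series of $X$ in degree $d_j$ along the $j$th axis alone, with insertion $\rho_{j,\eta}\sigma_{j,\nu}$. By \eqref{gluing} it is invertible, and by Theorem \ref{confined} it is rational. Substituting \eqref{legs} into \eqref{gluing} gives
\[
\chi\big(Z_\beta^{\tau\sigma_{1,\nu_1}\sigma_{2,\nu_2}\sigma_{3,\nu_3}}\big)=\sum_{\bm\eta}c^\tau_{\bm\eta}\prod_{j=1}^3(A_j)_{\eta_j\nu_j}.
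\]
The left side is rational by Theorem \ref{confined}. Inverting $A_1\otimes A_2\otimes A_3$ shows that the $c_{\bm\eta}^\tau$ are rational. Finally, apply $\Psi_1\otimes\Psi_2\otimes\Psi_3$ to \eqref{legs} and use the one-leg theorem.
\end{proof}

In cohomology, Pandharipande and Pixton \cite{PP} also reduce three legs to one. They argue geometrically and deduce rationality from the reduction, whereas here the reduction is a consequence of rationality.

\end{document}
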